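# Characters and $K$-theory of discrete groups without finiteness conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a discrete group whose homology with $p$-primary coefficients is killed in high dimensions by a fixed power of $p$. After extending scalars, we compute the $p$-adic $K$-theory ring of $B\Gamma$, and its Morava $E$-theory at every height, from the cohomology of centralizers. No finiteness condition is imposed, and the hypothesis is necessary once coefficients are allowed. The main step also shows that a group of type $FP_\infty$ and finite rational cohomological dimension has a finite-dimensional classifying space for proper actions.

## 0. Introduction

Let $\Gamma$ be a discrete group and $p$ a prime. For finite $\Gamma$, the $K$-theory of $B\Gamma$ is determined by representations [At], and the resulting character theory extends to Morava $E$-theory [HKR]. Adem [A1, A2] showed that for many infinite groups the part of $K_p^*(B\Gamma)\otimes\mathbb C_p$ not seen by characters is given by the cohomology of centralizers. He assumed finite virtual cohomological dimension, finitely many conjugacy classes of elements of finite order, and homologically finite centralizers. Lück [L2] replaced these assumptions by the existence of a cocompact classifying space $\underline E\Gamma$ for proper actions, or by somewhat weaker finiteness conditions (see also [JL]). Lück, Patchkoria and Schwede [LPS, Theorem B] obtained the formula at all heights, again for cocompact $\underline E\Gamma$.

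In this paper we prove the formula, multiplicatively and at all heights, under a single homological hypothesis, which we call $p$-boundedness. It holds for every group of finite virtual cohomological dimension, and for every group with a finite-dimensional $\underline E\Gamma$ and finite $p$-subgroups of bounded order. There may be infinitely many conjugacy classes of torsion elements, and the centralizers may have infinitely generated homology. We also show that the hypothesis cannot be weakened: it is equivalent to a small part of the formula with coefficients. For groups with a finite-dimensional $\underline E\Gamma$ it is equivalent to the formula itself.

The hypothesis mentions no action on a finite-dimensional space, so the main problem is to extract a dimension bound from it. This is done in §1 by a binomial operation, which turns a chain map of degree $N$ into a chain map of degree one with values in an $N$-th symmetric power. The $K$-theory is computed in §2.

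## 1. A boundedness condition on $\Gamma$

Let $\mathcal F$ be the family of finite subgroups of $\Gamma$ and $\mathcal F(p)$ the family of finite $p$-subgroups. For a family $\mathcal G$, let $E_{\mathcal G}\Gamma$ be a $\Gamma$-CW complex with isotropy in $\mathcal G$ on which every member of $\mathcal G$ has contractible fixed set. Thus $\underline E\Gamma=E_{\mathcal F}\Gamma$. We write $M^\vee=\operatorname{Hom}(M,\mathbb Q/\mathbb Z)$, so that $H_i(\Gamma;M)^\vee=H^i(\Gamma;M^\vee)$. A module is *$p$-primary* if each element is killed by a power of $p$.

**Definition 1.1.** Let $d\ge0$ and $N\ge1$.

(a) $\Gamma$ is *bounded*, with bound $(d,N)$, if $N\cdot H^{d+1}(\Gamma;M)=0$ for every $\mathbb Z\Gamma$-module $M$.

(b) $\Gamma$ is *$p$-bounded*, with $p$-bound $(d,N)$, if $N$ is a power of $p$ and $N\cdot H_{d+1}(\Gamma;M)=0$ for every $p$-primary $\mathbb Z\Gamma$-module $M$.

By dimension shifting, the same then holds in all degrees above $d$. By Shapiro's lemma, it holds for all subgroups. By duality, a bounded group is $p$-bounded for every $p$.

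**Theorem 1.2.** *Let $\Gamma$ be any discrete group.*

*(a) $\Gamma$ is bounded if and only if its finite subgroups have bounded order and $\underline E\Gamma$ has a finite-dimensional model.*

*(b) $\Gamma$ is $p$-bounded if and only if its finite $p$-subgroups have bounded order and there is a $D$ such that the Bredon homology $H_i^\Gamma(E_{\mathcal F(p)}\Gamma;\mathcal M)$ vanishes for all $i>D$ and all covariant coefficient systems $\mathcal M$ of $p$-primary groups.*

**Corollary 1.3.** *A group of type $FP_d$ with $\operatorname{cd}_{\mathbb Q}\Gamma\le d$ is bounded, and so has a finite-dimensional $\underline E\Gamma$. If it is torsion-free, it has finite cohomological dimension over $\mathbb Z$.*

For such groups the bound on the orders of finite subgroups is due to Kropholler [K] in the $FP_\infty$ case and to Leary and Nucinkis [LN1] in general. Kropholler and Mislin [KM] construct a finite-dimensional $\underline E\Gamma$ for $FP_\infty$ groups in Kropholler's class $\mathbf H\mathfrak F$. We know of no earlier proof of Corollary 1.3 without such an assumption.

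**Example 1.4.** If $\Gamma$ has a subgroup of index $N$ and cohomological dimension $d$, the transfer shows that $(d,N)$ is a bound. This includes the groups of type VF with no cocompact $\underline E\Gamma$ constructed in [LN2].

**Example 1.5.** Suppose that $\Gamma$ acts with finite isotropy on a mod $p$ acyclic complex of dimension $D$, and that its finite $p$-subgroups have order at most $p^k$. For $p$-primary $M$, the equivariant homology spectral sequence converges to $H_*(\Gamma;M)$. Its bottom row vanishes beyond degree $D$, and its other rows are killed by $p^k$. Hence $(D,p^{k(D+1)})$ is a $p$-bound. In particular, a group with a cocompact $\underline E\Gamma$ is $p$-bounded.

The next lemma is the key to Theorem 1.2. It is in the spirit of Serre's use of products in his theorem on subgroups of finite index [B, VIII.3], and of the simplicial treatment of nonadditive functors by Dold and Puppe [DP].

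For a group $W$, let $EW$ be the standard free contractible simplicial $W$-set, let $Y$ be its $d$-skeleton, and put $SP^NY=Y^N/\Sigma_N$. This simplicial set has dimension at most $Nd$. A simplex of $SP^NY$ is a multiset of $N$ elements of a free $W$-set. Its stabilizer acts freely on the support and preserves multiplicities, so it has order dividing $N$. All chain complexes of simplicial sets are normalized.

**Lemma 1.6.** *(a) If $(d,N)$ is a bound for $W$, there is an augmentation-preserving $W$-chain map $C_*(EW)\to C_*(SP^NY)$.*

*(b) Let $(d,N)$ be a $p$-bound for $W$, and let $Z\subset EW$ be an invariant simplicial subset with finitely many orbits of nondegenerate simplices. Then there is an augmentation-preserving $W$-chain map $C_*(Z;\mathbb F_p)\to C_*(SP^NY;\mathbb F_p)$.*

*Proof.* In case (a) put $Z=EW$ and $\Lambda=\Lambda'=\mathbb Z$. In case (b) put $\Lambda=\mathbb Z/pN$ and $\Lambda'=\mathbb F_p$. Let
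$$\Omega=\partial C_{d+1}(EW;\Lambda)\subset C_d(Y;\Lambda).$$
The boundary map defines a cocycle $u:C_{d+1}(EW)\to\Omega$.

We claim that the restriction of $Nu$ to $Z$ is a coboundary. In case (a) this is the hypothesis. In case (b) the complex $C_*(Z)$ is finitely generated and free, so $H^{d+1}(Z/W;\Omega)^\vee=H_{d+1}(Z/W;\Omega^\vee)$. The pairing of $Nu$ with a class $w$ of the latter group equals the pairing of $u$ with $N$ times the image of $w$ in $H_{d+1}(W;\Omega^\vee)$. This is zero, which proves the claim.

Write $Nu|_Z=h\partial$ with $h:C_d(Z)\to\Omega$, and let $\iota$ denote inclusion followed by reduction to $\Lambda$. Define $s:C_*(Z)\to C_*(Y;\Lambda)$ to be $N\iota$ below degree $d$, $N\iota-h$ in degree $d$, and zero above. This is a $W$-chain map, and it multiplies the augmentation by $N$. By the Dold–Kan correspondence it gives a simplicial $W$-map
$$Z\longrightarrow\Lambda[Y]$$
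which sends every simplex to a linear combination with coefficient sum $N$.

For a set $T$, identify $SP^NT$ with the set of monomials of degree $N$ in variables $x_t$, $t\in T$. Define a nonadditive map $\beta:\Lambda[T]\to\Lambda'[SP^NT]$ by
$$\beta\Big(\sum a_t\,t\Big)=\text{the homogeneous part of degree $N$ of }\ \prod_t(1+x_t)^{a_t}.$$
In case (b) this is well defined because $(1+x)^{pN}=1+x^{pN}$ modulo $p$. The map $\beta$ is natural in $T$, since a map of sets $f$ acts by the substitution $x_t\mapsto x_{f(t)}$. Setting all variables equal shows that an element with coefficient sum $N$ goes to an element with coefficient sum $\binom NN=1$.

Applying $\beta$ in each simplicial degree gives a simplicial $W$-map $Z\to\Lambda[Y]\to\Lambda'[SP^NY]$. Extend it linearly and normalize. ∎

*Proof of Theorem 1.2.* The two "if" statements follow from the spectral sequence argument of Example 1.5. In (a) one uses cohomology, and in (b) the bottom row of the $E^2$-term is a Bredon homology group.

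For the converses, let $\mathcal G=\mathcal F$ in case (a) and $\mathcal G=\mathcal F(p)$ in case (b). Let $(d,N)$ be a bound or a $p$-bound, respectively. We stratify by isotropy, as in [CK, KM, L1].

*Step 1: finite subgroups and Weyl groups.* Let $H\in\mathcal G$. Dimension shifting, from $\hat H^0(H;\mathbb Z)$ in case (a) and from $\hat H^0(H;\mathbb Z/|H|)$ in case (b), gives a module of the permitted kind with (co)homology $\mathbb Z/|H|$ in degree $d+1$. So $|H|$ divides $N$. In particular, chains in $\mathcal G$ have length at most $\ell=\lfloor\log_2N\rfloor$.

Put $W=N_\Gamma(H)/H$, and consider the Lyndon–Hochschild–Serre spectral sequence of $N_\Gamma(H)\to W$ with coefficients in a $W$-module. All rows except the bottom one are killed by $N$. The term of degree $d+1$ in the bottom row meets at most $d$ differentials, and its limit is killed by $N$. Hence $W$ has bound, or $p$-bound, $(d,N')$ with $N'=N^{d+1}$.

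*Step 2: the strata over finite subgroups.* Take for $X=E_{\mathcal G}\Gamma$ the join of countably many copies of $\coprod_{H\in\mathcal G}\Gamma/H$. This is a simplicial complex in which stabilizers fix simplices pointwise. Put
$$X^{>H}=\bigcup_{K>H}X^K,\qquad C_H=C_*(X^H,X^{>H}).$$
Then $C_H$ is a complex of free $\mathbb ZW$-modules. Let $S\le W$ be a subgroup whose preimage lies in $\mathcal G$. We claim that, over $S$, the complex $C_H$ is homotopy equivalent to a free complex concentrated in degrees $0,\dots,\ell$.

Let $\Delta$ be the order complex of the poset $\{K\in\mathcal G:K>H\}$. It has dimension less than $\ell$. Sending a simplex of $X^{>H}$ to its stabilizer is an equivariant order-reversing map to this poset. The preimage of $\{K':K'\ge K\}$ is the face poset of the contractible complex $X^K$. By Quillen's fibre lemma [Q, 1.6], the map is a homotopy equivalence. Since $X^H$ is contractible, $C_H$ is quasi-isomorphic over $W$ to the augmented complex $\tilde C_*(\Delta)$, shifted up by one. This settles the case $S=1$.

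For $S\ne1$ we use an argument of Brown and Quillen. If $1\ne T\le S$ has preimage $\tilde T$, the inequalities $K\le K\tilde T\ge\tilde T$ contract $\Delta^T$. Intersections of these subcomplexes have the same form, so their finite union $\Delta'$ is acyclic. Thus $\tilde C_*(\Delta)$ is quasi-isomorphic over $S$ to the free complex $C_*(\Delta,\Delta')$. Quasi-isomorphic free complexes that are bounded below are homotopy equivalent, and the claim follows.

*Step 3: the strata over $W$.* Put $D=N'd+\ell$ and $B=C_*(SP^{N'}Y)\otimes C_H$, with the diagonal action of $W$. This complex has a finite filtration, split in each degree, whose quotients are sums of complexes $\operatorname{Ind}_S^WC_H$ shifted by at most $N'd$. Each $|S|$ divides $N'$, so Step 2 applies. For every $W$-module $M$ we get
$$H_i(B\otimes_WM)=0=H^i(\operatorname{Hom}_W(B,M))\qquad(i>D).$$

The augmentation $C_*(EW)\otimes C_H\to C_H$ is a $W$-homotopy equivalence. In case (a) it factors through $B$ by Lemma 1.6, so $H^i(\operatorname{Hom}_W(C_H,M))=0$ for $i>D$.

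In case (b), let $M$ be an $\mathbb F_pW$-module. For each $Z$ as in Lemma 1.6, the map
$$(C_*(Z)\otimes C_H)\otimes_WM\longrightarrow C_H\otimes_WM$$
factors through $B\otimes_WM$, so it is zero on $H_i$ for $i>D$. Passing to the union of all $Z$ gives $H_i(C_H\otimes_WM)=0$ for $i>D$. Extensions and direct limits give the same for all $p$-primary $M$.

*Step 4: conclusion.* Filter the Bredon chain complex of $X$ by the order of the isotropy group. The filtration is finite, and its quotients are sums of complexes $C_H\otimes_W\mathcal M(\Gamma/H)$. This proves (b).

In case (a), the corresponding filtration of cochains shows that Bredon cohomology vanishes above $D$ for all coefficient systems. By [LM, Theorem 0.1], this implies that $\underline E\Gamma$ has a model of dimension at most $\max(3,D)$. ∎

*Proof of Corollary 1.3.* The argument for boundedness is essentially that of [K, LN1]. Take a projective resolution $P_*$ of $\mathbb Z$ with $P_d$ finitely generated. Put $\Omega=\partial P_{d+1}$, and let $u:P_{d+1}\to\Omega$ be the boundary map. Since $\operatorname{cd}_{\mathbb Q}\Gamma\le d$, we have $u=h\partial$ for some $h:P_d\to\Omega\otimes\mathbb Q$. A multiple $Nh$ takes values in $\Omega$, so $Nu$ is a coboundary. Every cocycle of degree $d+1$ factors through $u$, so $(d,N)$ is a bound. Now apply Theorem 1.2(a). ∎

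## 2. The character formula

Fix $n\ge1$, and let $E$ be Morava $E$-theory of height $n$ over $\mathbb F_{p^n}$. For $n=1$ we take $p$-adic $K$-theory $K_p$. The theory $E$ is even periodic, and $E^0$ is a torsion-free, Noetherian, compact pro-$p$ ring. Tensor products in this section are over $E^0$. We use two known facts.

- **(E1)** For finite $P$, the $E^*$-module $E^*(BP)$ is finitely generated [GS, Corollary 4.4]. For a finite abelian $p$-group $A$ it is even and free, and $E^*(BA\times Y)=E^0(BA)\otimes E^*(Y)$ for all $Y$ [HKR, §5].

- **(E2)** There is an $E^0$-algebra $L$, faithfully flat over $E^0[1/p]$, with algebra maps $E^0(BA)\to L$ for $A=(\mathbb Z/p^k)^n$, having the following property. If $|P|$ divides $p^k$, restriction along the homomorphisms $A\to P$ identifies $L\otimes E^*(BP)$ with the ring of conjugation-invariant functions $\operatorname{Hom}(A,P)\to L\otimes E^*$ [HKR, Theorem C].

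For $n=1$ we have $L=\mathbb Q_p(\mu_{p^\infty})$, which we may enlarge to $\mathbb C_p$, the completed algebraic closure of $\mathbb Q_p$. For a finite $p$-group $P$ we have $K_p^0(BP)=R(P)\otimes_{\mathbb Z}\mathbb Z_p$ [At], and (E2) is ordinary character theory.

Below, $(\alpha)$ runs over the conjugacy classes of $n$-tuples of commuting elements of $p$-power order in $\Gamma$, and $C(\alpha)$ is the centralizer. For $n=1$ we write $(\gamma)$.

**Theorem 2.1.** *Let $\Gamma$ be any discrete group with $p$-bound $(d,N)$. There is an isomorphism of $\mathbb Z/2$-graded $L$-algebras*
$$\chi:\ L\otimes E^*(B\Gamma)\ \xrightarrow{\ \cong\ }\ \bigoplus_{i=0}^{d}\ L\otimes\prod_{(\alpha)}H^i(C(\alpha);E^0),$$
*whose component $i=0$ is given by characters.*

To put this in Adem's form, let
$$R_p(\Gamma)=\varprojlim_{P\in\mathcal F(p)}R(P)\otimes_{\mathbb Z}\mathbb Z_p,$$
the limit being taken over inclusions and conjugations. This is the $p$-adic version of the ring in [A3]. As explained there, actual representations of $\Gamma$ need not separate conjugacy classes of elements of finite order, so the limit has to replace the ring defined in [A1].

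**Corollary 2.2.** *If $\Gamma$ has $p$-bound $(d,N)$, restriction to finite $p$-subgroups gives an exact sequence*
$$0\to I_p\to K_p^*(B\Gamma)\otimes\mathbb C_p\xrightarrow{\ \varphi_p\ }R_p(\Gamma)\otimes\mathbb C_p\to0 .$$
*The map $\varphi_p$ has a ring section. Characters identify its target with $\big(\prod_{(\gamma)}\mathbb Z_p\big)\otimes\mathbb C_p$, and there is a multiplicative isomorphism*
$$I_p\cong\bigoplus_{i=1}^d\Big(\prod_{(\gamma)}H^i(C(\gamma);\mathbb Z_p)\Big)\otimes\mathbb C_p .$$

We turn to the converse. Call $T$ a *coefficient spectrum* if it is a bounded below spectrum with a $\Gamma$-action and $H_i(T;\mathbb Z)=0$ for large $i$. Write $T_{h\Gamma}$ for its homotopy orbits. The Chern character (Lemma 2.8 below) gives a map
$$\operatorname{ch}_T:\ K_p^0(T_{h\Gamma})\otimes\mathbb C_p\longrightarrow\prod_i\big(H^{2i}(T_{h\Gamma};\mathbb Z_p)\otimes\mathbb C_p\big).$$
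For $T=S^0$ this is the factor $\gamma=1$ of $\chi$ in even degrees. Let $\delta$ be the function on elements of $p$-power order that equals $1$ at the identity and $0$ elsewhere.

**Theorem 2.3.** *(a) A discrete group $\Gamma$ is $p$-bounded if and only if $\operatorname{ch}_T$ is surjective for every coefficient spectrum $T$.*

*(b) Suppose that $\Gamma$ acts with finite isotropy on a finite-dimensional mod $p$ acyclic complex. Then the following are equivalent:*

1. *the conclusion of Theorem 2.1 holds, for some $d$, at every height;*
2. *$\delta$ is the character of an element of $K_p^0(B\Gamma)\otimes\mathbb C_p$;*
3. *the finite $p$-subgroups of $\Gamma$ have bounded order.*

**Example 2.4.** Under the hypotheses of [A1], the products are finite and $H^i(C(\gamma);\mathbb Z_p)\otimes\mathbb C_p=H^i(C(\gamma);\mathbb C_p)$. The Chern character and the transfer then identify $I_p$ with the sum in [A1, Theorem 2.1]. For cocompact $\underline E\Gamma$, Theorem 2.1 reduces in the same way to [LPS, Theorem B].

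**Example 2.5.** In general one cannot use cohomology with field coefficients. For $\Gamma=\mathbb Z[1/p]$, the space $B\Gamma$ is mod $p$ acyclic, so $K_p^1(B\Gamma)=0$, although $H^1(\Gamma;\mathbb C_p)\ne0$.

In the other direction, let $\Gamma$ be the free product of the groups $\langle a,t\mid tat^{-1}=a^{1+p^m}\rangle$ for $m\ge1$. It has cohomological dimension two and $H^2(\Gamma;\mathbb C_p)=0$. Yet the even part of $I_p$ is $\big(\prod_m\mathbb Z/p^m\big)\otimes\mathbb C_p\neq0$.

**Example 2.6.** The group $SL_m(\mathbb F_q[t])$, $m\ge2$, acts with finite isotropy on a Bruhat–Tits building. It is not virtually torsion-free and has no cocompact $\underline E\Gamma$. If $p\nmid q$, its finite $p$-subgroups inject into $SL_m(\mathbb F_q)$, and Theorem 2.1 applies. If $p\mid q$, they have unbounded order, and the formula fails.

**Example 2.7.** The formula is false for groups in general, even torsion-free ones. The Kan–Thurston construction, in the form given in [BDH], yields a torsion-free $\Gamma$ with a homology equivalence $B\Gamma\to B\mathbb Z/p$. For $n=1$, the two sides of Theorem 2.1 then have dimensions $p$ and $1$. Thus it is not enough to impose Definition 1.1 on trivial modules.

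On the other hand, an infinite direct sum of nontrivial torsion-free acyclic groups satisfies the formula trivially, without being $p$-bounded. So coefficients cannot be omitted from Theorem 2.3(a).

The proofs use two lemmas. The first says that the Chern character has bounded denominators in each degree, a fact that is classical for $K$-theory.

**Lemma 2.8.** *On bounded below spectra $Z$, the components of the Chern–Dold character lift to natural maps*
$$\operatorname{ch}_i:E^q(Z)\to H^i(Z;E^{q-i})[1/p].$$
*These are $E^0$-linear, commute with suspension, and together are multiplicative. For connective $Z$, the map $p^a\operatorname{ch}_i$ takes values in the image of $H^i(Z;E^{q-i})$, with $a$ depending only on $i$ and $q$. On a wedge of $i$-spheres, $\operatorname{ch}_i$ is the localization map.*

*Proof.* A class in $E^q(Z)$ is represented by a map to $U=\tau_{\ge-c}\Sigma^qE$, for $c$ large. The positive stable stems are finite, so each Hurewicz map $\pi_jU\to H_jU$ has kernel and cokernel of finite exponent. In particular, $H_jU$ has finite exponent for $j\not\equiv q \pmod 2$, and its torsion subgroup has finite exponent for all $j$.

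Let $i\equiv q\pmod 2$ and $G=E^{q-i}=\pi_i\Sigma^qE$. The universal coefficient theorem gives
$$H^i(U;G)[1/p]\cong\operatorname{Hom}(\pi_iU,G)[1/p]\hookrightarrow\operatorname{Hom}(\pi_iU,G[1/p])=H^i(U;G[1/p]).$$
The Chern–Dold class on the right is the image of the canonical map $\pi_iU\to G$. It therefore has a unique lift to the group on the left, and this lift defines $\operatorname{ch}_i$.

By the Künneth theorem, the same injectivity holds for a smash product of two such spectra, in degrees of the appropriate parity. So independence of $c$, linearity, stability and multiplicativity follow, in these universal examples, from the same properties of the Chern–Dold character. The last two assertions are clear from the construction. ∎

For any spectrum $Z$, the groups $E^q(Z)$ and $H^q(Z;E^0)$ are the inverse limits of their values on finite subspectra, because inverse limits are exact on compact groups. They are therefore compact pro-$p$ groups, naturally in $Z$. So the next lemma applies to all the theories used below.

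**Lemma 2.9.** *Let $\Gamma$ be $p$-bounded, let $X=E_{\mathcal F(p)}\Gamma$, and let $D$ be as in Theorem 1.2(b). Let $F^*$ be an additive $\Gamma$-cohomology theory whose values on the orbits $\Gamma/P$, $P\in\mathcal F(p)$, form coefficient systems of compact pro-$p$ groups. Then restriction identifies $F^q(X)$ with the image of $F^q(X^{(D+1)})\to F^q(X^{(D)})$.*

*Proof.* The groups $F^*(X^{(j)},X^{(j-1)})$ form the Bredon cochain complexes with these coefficients. Their cohomology vanishes for $j>D$, by Theorem 1.2(b) and Pontryagin duality.

Let $J_j$ be the image of $F^q(X^{(j+1)})\to F^q(X^{(j)})$, and suppose $j\ge D$. We show that $J_{j+1}\to J_j$ is bijective.

The obstruction to extending a class from $X^{(j+1)}$ to $X^{(j+2)}$ is a cocycle of degree $j+2$, hence a coboundary. It can be removed by altering the class without changing its restriction to $X^{(j)}$. This proves surjectivity.

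An element of $J_{j+1}$ that vanishes on $X^{(j)}$ comes from a cochain of degree $j+1$. This cochain is a cocycle, because the element extends to $X^{(j+2)}$. It is therefore a coboundary, and the element is zero. This proves injectivity.

So the tower $F^q(X^{(j)})$ is pro-isomorphic to the constant tower $J_D$, and the Milnor sequence finishes the proof. ∎

*Proof of Theorem 2.1.* Put $A=(\mathbb Z/N)^n$. The orders of the finite $p$-subgroups divide $N$, so the tuples $\alpha$ are the homomorphisms $A\to\Gamma$.

*Step 1: the character map.* We follow [HKR, LPS], keeping track of denominators. For a $\Gamma$-CW complex $X$ with isotropy in $\mathcal F(p)$, put
$$\mathcal LX=\coprod_{(\alpha)}EC(\alpha)\times_{C(\alpha)}X^{\alpha(A)}.$$
The homomorphisms $A\times C(\alpha)\to\Gamma$, $(a,c)\mapsto\alpha(a)c$, give a natural map $BA\times\mathcal LX\to X_{h\Gamma}$. Using (E1), the map $E^0(BA)\to L$ and Lemma 2.8, we obtain
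$$\chi_X:\ L\otimes E^q(X_{h\Gamma})\longrightarrow L\otimes E^q(\mathcal LX)\longrightarrow\prod_iL\otimes H^i(\mathcal LX;E^{q-i}).$$
The same definition applies to pairs. Since $L$ is flat, $\chi$ is a multiplicative transformation of $\Gamma$-cohomology theories. These theories are not additive, so infinite unions of orbits need a separate argument.

*Step 2: $\Gamma$-sets.* Let $X=\coprod_{j\in J}\Gamma/P_j$. The groups $P_j$ fall into finitely many isomorphism types, so we may assume that all are isomorphic to one group $P$. Then $X_{h\Gamma}\simeq\coprod_JBP$, and $\mathcal LX$ is a union of $J$ copies of $\coprod_{(\beta:A\to P)}BC_P(\beta)$.

The cohomology of $\mathcal LX$ in positive degrees is killed by $N$, so only the factor $i=0$ survives in the target. For a finitely generated $E^0$-module $M$ we have $\prod_JM=M\otimes\prod_JE^0$, naturally in $M$. By (E1), $\chi_X$ is thus the isomorphism (E2) tensored with $\prod_JE^0$.

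*Step 3: passage to $X=E_{\mathcal F(p)}\Gamma$.* By Step 2, suspension and the five lemma, $\chi$ is an isomorphism on every skeleton of $X$. Apply Lemma 2.9 to the additive theories $E^*((-)_{h\Gamma})$ and $H^*(\mathcal L(-);E^t)$. Flat tensor products and direct products preserve images. So the source and the target of $\chi_X$ are each the image of the restriction map from $X^{(D+1)}$ to $X^{(D)}$. Hence $\chi_X$ is an isomorphism.

Finally, $X_{h\Gamma}\simeq B\Gamma$ and $\mathcal LX\simeq\coprod_{(\alpha)}BC(\alpha)$. The group $H^i(C(\alpha);E^0)$ is the Pontryagin dual of a homology group of $C(\alpha)$ with $p$-primary coefficients. For $i>d$ it is therefore killed by $N$, for all $\alpha$, and only the degrees $0,\dots,d$ remain. ∎

*Proof of Corollary 2.2.* Characters of elements of $R_p(\Gamma)$ take values in the finite free $\mathbb Z_p$-module $\mathbb Z_p[\mu_N]$. They therefore define a map
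$$R_p(\Gamma)\otimes\mathbb C_p\to\Big(\prod_{(\gamma)}\mathbb Z_p\Big)\otimes\mathbb C_p.$$
This map is injective, by Step 2 applied to $\coprod_{P\in\mathcal F(p)}\Gamma/P$. Its composite with $\varphi_p$ is the component $i=0$ of $\chi$, which is surjective. So it is an isomorphism, and all the assertions follow from Theorem 2.1. ∎

*Proof of Theorem 2.3.* We begin with (b). Example 1.5 and Theorem 2.1 show that 3 implies 1, and clearly 1 implies 2. Suppose that $\delta$ is the character of a finite sum $\sum x_j\otimes\lambda_j$, with $x_j\in K_p^0(B\Gamma)$ and $\lambda_j\in\mathbb C_p$. Restrict to $P\in\mathcal F(p)$ and take the multiplicity of the trivial representation. This gives $1/|P|\in\sum_j\mathbb Z_p\lambda_j$, which bounds $|P|$.

For (a), suppose first that $\Gamma$ is $p$-bounded. Theorem 2.1 provides an idempotent $e\in K_p^0(B\Gamma)\otimes\mathbb C_p$ with character $\delta$. Consider the transformation of cohomology theories in $X$
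$$\operatorname{ch}:\ e\cdot\big(K_p^q((X_+\wedge T)_{h\Gamma})\otimes\mathbb C_p\big)\longrightarrow\prod_{i\equiv q\ (2)}\big(H^i((X_+\wedge T)_{h\Gamma};\mathbb Z_p)\otimes\mathbb C_p\big).$$
It suffices to show that this is an isomorphism for $X=E_{\mathcal F(p)}\Gamma$. As in Steps 2 and 3 above, we reduce to a $\Gamma$-set $X$ whose stabilizers are all isomorphic to one group $P$. Then $(X_+\wedge T)_{h\Gamma}=T'_{hP}$, where $T'$ is a wedge of copies of $T$.

By Step 2, $e$ acts as $|P|^{-1}$ times the regular representation, that is, as $|P|^{-1}\operatorname{tr}\circ\operatorname{res}$. So restriction identifies the source with the $P$-invariants of $K_p^q(T')\otimes\mathbb C_p$. Likewise it identifies the target with the $P$-invariants of $\prod_i\big(H^i(T';\mathbb Z_p)\otimes\mathbb C_p\big)$. The spectrum $T'$ has a CW model with cells in finitely many dimensions. Hence $\operatorname{ch}$ is an isomorphism for $T'$, by Lemma 2.8 and the five lemma, and therefore also on invariants.

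Now suppose that $\Gamma$ is not $p$-bounded. We construct a $T$ for which $\operatorname{ch}_T$ is not surjective. Put
$$\Omega_d=\partial C_{d+1}(E\Gamma),\qquad M_{d,m}=\operatorname{Hom}(\Omega_d,\mathbb Z/p^m).$$
Let $M$ be a module killed by $p^m$. A character of $H_{d+1}(\Gamma;M)$ is a class in $H^{d+1}(\Gamma;M^\vee)$, so it is represented by a $\Gamma$-map $\Omega_d\to M^\vee$. The adjoint map $M\to M_{d,m}$ shows that the character factors through $H_{d+1}(\Gamma;M_{d,m})$. Every $p$-primary module is a union of such modules $M$. Since $\Gamma$ is not $p$-bounded, it follows that $\bigoplus_mH_{d+1}(\Gamma;M_{d,m})$ has infinite exponent for every $d$.

These modules can be realized by spectra. Let $Q_d$ be the $d$-fold desuspension of the fibre of $\Sigma^\infty E\Gamma^{(d)}_+\to S^0$. It has a $\Gamma$-action, and it is a wedge of $0$-spheres with homology $\Omega_d$. Its dual $F(Q_d,S^0)$ is a product of $0$-spheres. Since $H\mathbb Z$ has finite type, the homology of this dual is $\operatorname{Hom}(\Omega_d,\mathbb Z)$, concentrated in degree zero. Let $T$ be the wedge of countably many copies of
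$$\bigvee_{d,m}F(Q_d,S^0)/p^m .$$
This is a coefficient spectrum. Its homology is a countable sum of copies of $\bigoplus_{d,m} M_{d,m}$, concentrated in degree zero.

For $i\ge1$, the group $B_i=H_{2i-1}(T_{h\Gamma})$ is a countable sum of $p$-primary groups of infinite exponent. By universal coefficients, $G_i=H^{2i}(T_{h\Gamma};\mathbb Z_p)$ equals $B_i^\vee$. Choose $g_i\in G_i$ whose restriction to the $r$-th summand is injective on some cyclic subgroup of order $p^{r+1}$, for every $r\ge0$. Then $p^rg_i\notin p^{r+1}G_i$ for all $r$. Thus $g_i$ is not divisible by $p$ modulo torsion.

By Lemma 2.8, choose $a_i$ such that $p^{a_i}\operatorname{ch}_{2i}$ is integral, and let $y=(p^{-a_i-i}g_i)_{i\ge1}$, with zero components for $i\le0$. Suppose that $y$ lies in the image of $\operatorname{ch}_T$. Applying a $\mathbb Q_p$-linear retraction $\mathbb C_p\to\mathbb Q_p$, we get $y=p^{-b}\operatorname{ch}(x)$ for some $x\in K_p^0(T_{h\Gamma})$ and some $b\ge0$. For $i>b$ this makes $g_i$ divisible by $p$ modulo torsion, a contradiction. ∎
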